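\documentclass[10pt, a4paper, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathrsfs, booktabs, enumitem, hyperref}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{corollaryA}{Corollary A}
\newtheorem*{corollaryB}{Corollary B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{construction}[lemma]{Construction}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathscr{F}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}

\title{Singularities of foliations and the existence of local quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
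We prove a Frobenius theorem for singular holomorphic foliations of any rank and corank on a complex manifold.
A foliation is log-terminal along its singular set if and only if it is terminal there, if and only if it is locally given by a flat map whose fibres have rational singularities.
For a log-canonical foliation, the points with no local quotient form an analytic set, which is a union of log-canonical centres.
Neither local freeness nor algebraic integrability is assumed.
We also disprove, in every corank at least two, the conjecture of Cascini and Spicer that a canonical algebraically integrable foliation is induced by a morphism.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Bongiorno \cite{Bon26} showed that the singularities of the Minimal Model Program control the local existence of quotient spaces, for foliations which come from a presentation of an algebraic stack.
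Such a foliation is locally free, has algebraic leaves, and is already integrated by a groupoid.
We show that on a manifold the discrepancies alone produce both the groupoid and the quotient.

Let $\F$ be a foliation of rank $r$ and corank $q$ on a complex manifold $X$, with singular set $S$.
Locally, $\F$ is defined by a $q$-form $\omega$ whose zero set is $S$.
A \emph{local quotient} of $\F$ at $x$ is a holomorphic germ $f : (X, x) \rightarrow (\C^q, 0)$ such that
\[
df := df_1 \wedge \ldots \wedge df_q = (\text{unit}) \cdot \omega.
\]
Let $\Sigma \subseteq S$ be the set of points at which there is no local quotient.

\begin{mainthm}
Let $\F$ be a foliation of rank $r$ and corank $q$ on a complex manifold $X$.
\begin{enumerate}
\item Suppose that $\F$ is log-canonical.
Then $\Sigma$ is analytic, and each of its irreducible components is a log-canonical centre of dimension at least $r - 1$.
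At a point $x \notin \Sigma$, the local quotient $f$ is flat and unique up to an automorphism of $(\C^q, 0)$, and the pair $(X, \mathrm{div}(f_1 \cdots f_q))$ is log-canonical.
\item The following are equivalent:
\begin{enumerate}
\item $\F$ is terminal along $S$;
\item $\F$ is log-terminal along $S$;
\item at every point, $\F$ has a flat local quotient whose fibres have rational singularities.
\end{enumerate}
\end{enumerate}
\end{mainthm}

Here \emph{(log-)terminal along $S$} means that every divisor over $X$ with centre in $S$ has positive (log-)discrepancy.
The restriction on the centre is needed, since blowing up a leaf of a regular foliation of corank at least two gives a divisor of log-discrepancy zero.
If $X$ and $\F$ are algebraic, it is enough to test algebraic divisors, and the set $\Sigma$ in part (1) is Zariski closed.

The table places the theorem next to the classical theorem of Frobenius.

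\begin{table}[h]
\centering
\begin{tabular}{ccc}
\toprule
\textbf{Foliation} & \textbf{A local quotient exists} & \textbf{Its fibres} \\
\midrule
Regular & everywhere & smooth \\
Log-terminal along $S$ & everywhere & rational singularities \\
Log-canonical & off a union of log-canonical centres & of dimension $r$ \\
\bottomrule
\end{tabular}
\end{table}

Part (2) has a local and a global consequence.
By a \emph{separatrix} we mean an irreducible analytic germ of dimension $r$ which is tangent to $\F$ and not contained in $S$.

\begin{corollaryA}
Let $\F$ be log-terminal along $S$.
Then the conormal sheaf of $\F$ is locally free, every divisor with centre in $S$ is invariant, and exactly one separatrix passes through each point of $X$.
This separatrix is a complete intersection with rational singularities.
\end{corollaryA}

\begin{corollaryB}
Let $\F$ be a foliation of corank $q$ on a compact K\"ahler manifold, with normal sheaf $\mathscr{N}$.
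If $c_1(\mathscr{N})^{q+1} \neq 0$, then some divisor with centre in $S$ has non-positive log-discrepancy.
This applies to every foliation on $\PP^n$.
\end{corollaryB}

Our last result shows that canonical singularities do not give a global quotient, even when the leaves are algebraic.

\begin{theoremC}
For all $r \geq 1$ and $q \geq 2$, there is a smooth projective variety with a canonical, locally free, algebraically integrable foliation of rank $r$ and corank $q$ which is not induced by any morphism to a projective variety.
\end{theoremC}

\subsection*{Motivation}

Two problems motivate \cite{Bon26}.
The first is to describe the singularities of the Minimal Model Program for foliations of higher rank.
In rank one, McQuillan and Panazzolo proved that a singular vector field is log-canonical exactly when its linear part is not nilpotent (\cite[Fact I.ii.4]{MP13}).
For stacks with finite generic stabilisers, \cite{Bon26} proves that the stabiliser at a log-canonical point is a torus up to finite index, and deduces that a good moduli space exists \'etale locally.
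Belotto da Silva and Spicer have since extended the rank one criterion to all locally free foliations on manifolds (\cite[Theorem 1.1]{BS26}).
These results do not apply when $\F$ is not locally free, which already happens for the level sets of $x^2 + y^2 + z^2$.
Part (2) of the Main Theorem describes the terminal and log-terminal classes completely, with no assumption on the sheaf $\F$.

The closest earlier results are the singular Frobenius theorems of Malgrange.
In corank one, a local quotient exists if $\codim S \geq 3$ (\cite{Mal76}).
A log-terminal foliation of corank one satisfies this bound, so in that case the existence statement in part (2) follows from his theorem.
In higher corank, Malgrange also requires the conormal sheaf to be free (\cite{Mal77}), whereas for us freeness is a conclusion.
For corank one foliations on singular spaces, see \cite{CLN08} and, in dimension three, \cite{SS22}.

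The second problem is the conjecture of Cascini and Spicer (\cite[Conjecture 6.4.2]{CS25}, as stated in \cite{Bon26}).
It predicts that a canonical algebraically integrable foliation on a $\mathbb{Q}$-factorial klt projective variety is induced by a morphism to a projective variety.
This conclusion is known for F-dlt foliations (\cite[Theorem 2.1.9]{CHLX23}), in corank one (see \cite[Theorem B]{CL26}), and \'etale locally for foliations coming from stacks (\cite[Corollary B]{Bon26}).
By Theorem C, the conjecture holds in corank one only.

Our method needs $X$ to be smooth, while \cite{Bon26} allows normal spaces.
We also give no normal form at the points of $\Sigma$.

\subsection*{Key Examples}

The first example is the foliation of $\mathfrak{sl}_m$ by adjoint orbits.
Its quotient is the characteristic polynomial, which is well known to be flat with fibres having rational singularities.
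The foliation is therefore terminal along $S$.
Its corank is $m - 1$, while $S$ has codimension three for every $m$.

The second is $x \partial_x + \lambda y \partial_y$ on $\C^2$, with $\lambda \neq 0$.
It is log-canonical, and the origin is a log-canonical centre.
For $\lambda = -1$, the function $xy$ is a local quotient.
For all other $\lambda$, we have $\Sigma = \{0\}$.
Taking the product with a leaf $\C^{r-1}$ shows that the dimension bound in part (1) is sharp.

\subsection*{Main Ideas}

Let $n = \dim X$, and let $\FF \subseteq TX$ be the closure of the set of vectors tangent to $\F$ at regular points.

\begin{enumerate}[itemsep=0.5em, label=\textnormal{(\Roman*)}]
\item A divisor of $\FF$ lying over $S$ gives a divisor over $X$ of non-positive log-discrepancy (\S \ref{sec:cone}).
To prove this, we use a family of parabolas to pull $\F$ back to a foliation which is singular in codimension two, where reflexive sheaves are free.

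\item The pairs of nearby points on the same local leaf form a germ of manifold along the diagonal of $X \setminus S$.
We deform it to its normal cone, whose closure is $\FF$.
If $\FF$ has no divisor over $S$, then Hartogs' theorem extends this germ to an analytic set $\Gamma$ along the whole diagonal (\S \ref{subsec:extension}).

\item If $\F$ is log-canonical, then $\Gamma$ relates every point $x$ to some regular point $z$.
We use $\Gamma$ to carry the first integrals at $z$ back to $x$ (\S \ref{subsec:transport}).
\end{enumerate}

No resolution of singularities of $\F$ is used.
The germ in Step (II) is the graph of Bogomolov and McQuillan \cite{BM16}, and the step is a local analogue of the algebraicity criteria in \cite{BM16, Bos01, CP19}.
Step (I) was suggested by Musta\c{t}\u{a}'s description of rational complete intersection singularities by jet schemes \cite{Mus01}, and by the use of two-parameter families in the Nash problem \cite{dFD16}.

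\subsection*{Notation and Assumptions}

Throughout, $X$ is a connected complex manifold of dimension $n = r + q$, with $r, q \geq 1$.
A foliation is a saturated involutive coherent subsheaf $\F \subseteq \T_X$.
A local generator of $\det \F$ gives an $r$-vector field $\Pi$, and $\omega$ is the contraction of $\Pi$ with a volume form.
Both vanish exactly on $S$, and $\codim S \geq 2$.

A \emph{divisor over $X$} is a prime divisor $E$ on a manifold $X'$ with a proper bimeromorphic map $\pi$ onto an open subset of $X$.
Its \emph{centre} is $\pi(E)$, and $A_X(E)$ is its usual log-discrepancy.

We use the following standard facts.
\begin{itemize}
\item A reflexive sheaf on a manifold is locally free outside a set of codimension at least three.
\item Klt singularities are rational, and Gorenstein rational singularities are canonical (\cite[Theorem 5.22 and Corollary 5.24]{KM98}).
\item Let $D$ be a reduced Cartier divisor on a normal Gorenstein space $Y$. Then $(Y, D)$ is plt near $D$ if and only if $D$ is normal and klt (\cite[Theorem 5.50 and Proposition 5.51]{KM98}).
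\end{itemize}
The last two rest on resolution and relative vanishing, and hold for complex spaces (see \cite{Fuj22} for the analytic setting).
They are needed only in \S \ref{subsec:main_terminal}.

\section{Singularities of Foliations on Manifolds}
\label{sec:singularities}

We express discrepancies as orders of poles (\S \ref{subsec:discrepancies}) and bound them by means of dominant maps (\S \ref{subsec:dominant}).
We then study local quotients of log-canonical foliations (\S \ref{subsec:quotients}).

\subsection{Discrepancies}
\label{subsec:discrepancies}

Let $E \subseteq X'$ be a divisor over $X$, and let $\F'$ be the foliation induced on $X'$.

\begin{definition}
The \emph{discrepancy} $a(E)$ is the coefficient of $E$ in $K_{\F'} - \pi^* K_{\F}$.
The \emph{log-discrepancy} $A(E)$ equals $a(E)$ if $E$ is $\F'$-invariant, and $a(E) + 1$ otherwise.
The foliation is \emph{log-canonical} if $A(E) \geq 0$ for all $E$.
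In that case, the centres of the divisors with $A(E) = 0$ are its \emph{log-canonical centres}.
\end{definition}

Let $t$ be an equation of $E$ at a general point.
Near that point, the definition reads
\begin{align}
\label{eq:poles}
\Pi = t^{-a(E)} \, \Pi' = t^{-A(E)} \, \Pi'', \qquad \pi^* \omega = t^{A_X(E) - A(E)} \, \omega'',
\end{align}
where $\Pi'$, $\Pi''$ and $\omega''$ are nowhere vanishing sections of $\Lambda^r \T_{X'}$, $\Lambda^r \T_{X'}(-\log E)$ and $\Omega^q_{X'}(\log E)$.

\begin{lemma}
\label{lem:regular}
If the centre of $E$ is not contained in $S$, then $A(E) \geq a(E) \geq 0$.
\end{lemma}

\begin{proof}
Near a regular point there are functions $v_i$ with $\langle \Pi, dv_1 \wedge \ldots \wedge dv_r \rangle = 1$.
By (\ref{eq:poles}), $t^{a(E)} = \langle \Pi', \pi^*(dv_1 \wedge \ldots \wedge dv_r) \rangle$ is holomorphic.
\end{proof}

\subsection{Dominant Maps}
\label{subsec:dominant}

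Here $W$ is a connected manifold and $Z = \{\tau = 0\} \subseteq W$ is a smooth connected hypersurface.
A holomorphic map is \emph{dominant} if it is a submersion somewhere.
The first lemma is a form of Zariski's lemma \cite[Lemma 2.45]{KM98}.

\begin{lemma}
\label{lem:zariski}
Let $\gamma : W \rightarrow Y$ be a dominant map to a connected manifold, with $\gamma(Z)$ contained in a proper analytic subset.
\begin{enumerate}
\item There is a proper bimeromorphic map $Y' \rightarrow Y$ from a manifold such that $\gamma$ lifts to a map $\gamma'$ at the general points of $Z$, and the smallest analytic subset containing $\gamma'(Z)$ is a prime divisor.
If $Y$ is algebraic, the same holds with algebraic subsets and modifications throughout.
\item There is a composition $Y' \rightarrow Y$ of open immersions and blow-ups in smooth centres such that, near some point of $Z$, the map $\gamma$ lifts and sends $Z$ submersively to a smooth hypersurface.
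\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be the smallest analytic (resp. algebraic) subset containing $\gamma(Z)$.
It is irreducible, and a general point of $Z$ maps to its smooth locus.
If $\codim C \geq 2$, blow up $C$ and resolve the result.
The map $\gamma$ lifts at the general points of $Z$, and the lift sends $Z$ into the zero set of the Jacobian of the modification.
Hence the order of vanishing along $Z$ of the pullback of a local volume form drops.
This order is a non-negative integer, so the process stops, which proves (1).

For (2), argue in the same way, but before each step shrink source and target around a point where $\gamma|_Z$ has maximal rank.
Then $C = \gamma(Z)$ is a submanifold and $Z \rightarrow C$ is a submersion.
\end{proof}

\begin{lemma}
\label{lem:test}
Let $\gamma : W \rightarrow X$ be dominant with $\gamma(Z) \subseteq S$.
Suppose that, for an integer $k$ and a holomorphic section $\Theta$ of $\Lambda^r \T_W(-\log Z)$,
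\[
\tau^k \, \gamma^* \Pi = \gamma_* \Theta \quad \text{in } \gamma^* \Lambda^r \T_X.
\]
Then there are a divisor $E$ over $X$ and an integer $c \geq 1$ with $c A(E) \leq k$.
The centre of $E$ is the smallest analytic subset of $X$ containing $\gamma(Z)$.
\end{lemma}

\begin{proof}
Take $\gamma' : W \rightarrow X'$ and $E$ from part (1) of Lemma \ref{lem:zariski}.
The centre of $E$ is as stated.
A general point of $Z$ is mapped outside any given proper analytic subset of $E$, so (\ref{eq:poles}) holds near its image.
There $t \circ \gamma'$ is a unit times $\tau^c$ with $c \geq 1$, so $\gamma'_*$ sends logarithmic vector fields to logarithmic vector fields.
Thus $\tau^{k - cA(E)} \gamma'^* \Pi''$ is a holomorphic logarithmic $r$-vector.
As $\Pi''$ does not vanish, $k \geq cA(E)$.
\end{proof}

\begin{remark}
\label{rem:algebraic}
Let $X$ and $\F$ be algebraic, and let $E'$ be an analytic divisor with centre in $S$.
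Apply the proof above to $Z = E'$ and $k = A(E')$, using the algebraic version of Lemma \ref{lem:zariski}.
We get an algebraic divisor $E$ with centre in $S$ and $cA(E) \leq A(E')$.
With Lemma \ref{lem:regular}, this shows that being log-canonical, or log-terminal along $S$, can be tested on algebraic divisors (compare \cite[Proposition 2.3]{BS26}).
The terminal case then follows from part (2) of the Main Theorem.
\end{remark}

\subsection{Local Quotients}
\label{subsec:quotients}

Let $U \subseteq X$ be open, and let $f : U \rightarrow \C^q$ satisfy $df = (\text{unit}) \cdot \omega$.
For any local coordinates $y_1, \ldots, y_q$ on the target, the forms $d\log(y_i \circ f)$ are logarithmic along every divisor $E$.
Hence (\ref{eq:poles}) gives
\begin{align}
\label{eq:comparison}
A(E) \leq A_X(E) - \sum_{i=1}^q \ord_E (y_i \circ f).
\end{align}

\begin{lemma}
\label{lem:flat}
If $\F$ is log-canonical, then $f$ is flat, and no irreducible component of
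\[
K := \{ (x, \xi) \in TU : d_x f_1(\xi) = \ldots = d_x f_q(\xi) = 0 \}
\]
lies over $S$.
\end{lemma}

\begin{proof}
Let $B \subseteq S \cap U$ be irreducible and analytic, and work near a general point of $B$.
There $B$ is smooth, the differential of $f$ has constant corank $c \geq 1$ along $B$, and $f$ maps $B$ submersively onto a submanifold $\{y_1 = \ldots = y_m = 0\}$, with $m \geq c$.
Applied to the blow-up of $B$, (\ref{eq:comparison}) gives
\[
\codim B \geq \sum_{i \leq m} \ord_B (y_i \circ f) \geq m.
\]
If $B$ lies in a fibre, then $m = q$.
So all fibres have dimension $r$, and $f$ is flat.

If $m = c$, then the image of the differential is the tangent space of $f(B)$.
The functions $y_i \circ f$ with $i \leq m$ then vanish to order at least two along $B$, and $\codim B \geq 2c$.
So $\codim B > c$ in all cases, that is, $\dim B + (r + c) < n + r$.
Therefore the part of $K$ over $S$ has dimension less than $n + r$.
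But $K$ is defined by $q$ equations, so all its components have dimension at least $n + r$.
\end{proof}

\section{The Cone of Tangent Vectors}
\label{sec:cone}

We introduce the excess components of a foliation (\S \ref{subsec:excess}) and show that each of them gives a divisor of non-positive log-discrepancy (\S \ref{subsec:excess_discrepancy}).
No assumption is made on the singularities of $\F$ in this section.

\subsection{Excess Components}
\label{subsec:excess}

Let $\FF^{\circ} \subseteq TX$ be the total space of the bundle $\F|_{X \setminus S}$, and let $\FF$ be its closure.
It is an irreducible component of $\{(x, \xi) : \xi \wedge \Pi(x) = 0\}$, hence analytic of dimension $n + r$.
Put $\FF_S = \FF \setminus \FF^{\circ}$.

\begin{definition}
An \emph{excess component} is an irreducible component $D$ of $\FF_S$ of dimension $n + r - 1$.
Its \emph{centre} is its image in $X$.
\end{definition}

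An excess component is a closed cone, so its centre is its intersection with the zero section.
The centres are therefore irreducible analytic subsets of $S$, and they form a locally finite family.
They have dimension at least $r - 1$, because the fibres of $TX$ have dimension $n$.

\subsection{Excess Components and Discrepancies}
\label{subsec:excess_discrepancy}

\begin{proposition}
\label{prop:excess}
The centre of an excess component $D$ is the centre of a divisor $E$ over $X$ with $A(E) \leq 0$.
\end{proposition}

\begin{proof}
We work in a chart, so that $TX$ is an open subset of $\C^n \times \C^n$.

\emph{Step 1: coordinates on $\FF$.}
Let $\nu = (x, \xi) : M \rightarrow \FF$ be the germ of the normalisation at a general point of a divisor lying over $D$.
Then $M$ is smooth, $\nu^{-1}(\FF_S)$ is a smooth hypersurface $\{\sigma = 0\}$, and $\nu$ restricts to an immersion on this hypersurface.
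So we can complete $\sigma$ to coordinates $(\sigma, z_1, \ldots, z_{n+r-1})$ in which the $z_j$ are pullbacks of affine functions on $\C^{2n}$.
Write
\[
\nu_* \partial_{\sigma} = \sigma^e \eta, \qquad \eta = (\eta^0, \eta^1) : M \rightarrow \C^n \times \C^n,
\]
with $e \geq 0$ maximal.
Since the base point is general, $\eta$ vanishes nowhere.

Let $\delta$ be a holomorphic $\C^{2n}$-valued function on $M$, possibly depending on parameters, which is tangent to $\FF^{\circ}$ where $\sigma \neq 0$.
Then
\begin{align}
\label{eq:frame}
\delta = \lambda \eta + \sum_j \mu_j \, \nu_* \partial_{z_j} \quad \text{with $\lambda$ and $\mu_j$ holomorphic.}
\end{align}
Indeed, $\mu_j = dz_j(\delta)$ is holomorphic, and the remainder is holomorphic and proportional to $\eta$.

\emph{Step 2: a family of parabolas.}
Let $W$ be a neighbourhood of $Z := \{\sigma = \tau = 0\}$ in $M \times \C^n_y \times \C_{\tau}$, and define
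\[
\gamma : W \rightarrow X, \qquad \gamma = x + \tau \xi + \tau^2 y.
\]
This map is a submersion outside $Z$.
Where $\tau \neq 0$ this follows by varying $y$, and where $\tau = 0 \neq \sigma$ it holds because $\FF^{\circ} \rightarrow X$ is a submersion.
Hence $\gamma^{-1}(S)$ has codimension at least two, and $Z$ is one of its components.
After shrinking $W$ around a general point of $Z$, we have $\gamma^{-1}(S) = Z$.
The $q$-form $\gamma^* \omega$ on $W$ then vanishes exactly on $Z$.

Let $\mathscr{L} \subseteq \gamma^* \T_X$ be the kernel of the wedge product with $\gamma^* \Pi$.
It is reflexive and equals $\gamma^* \F$ outside $Z$.
Since $Z$ has codimension two, we may shrink again so that $\mathscr{L}$ has a basis $\ell_1, \ldots, \ell_r$.
We have
\begin{align}
\label{eq:determinant}
\gamma^* \Pi = (\text{unit}) \cdot \ell_1 \wedge \ldots \wedge \ell_r
\end{align}
outside $Z$, hence on $W$ by Hartogs' theorem.

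\emph{Step 3: lifting sections of $\mathscr{L}$.}
Write a section of $\mathscr{L}$ as $\ell = \ell^0 + \tau \ell^1 + \tau^2 \ell^2$, with $\ell^0$ and $\ell^1$ independent of $\tau$.
Where $\sigma \neq 0$, the foliation is given near $x$ by a submersion $h$ to $\C^q$, and $\FF^{\circ}$ has equation $d_x h(\xi) = 0$.
The coefficient of $\tau$ in the identity $d_{\gamma} h(\ell) = 0$ is
\[
d^2_x h(\xi, \ell^0) + d_x h(\ell^1) = 0.
\]
As $d^2_x h$ is symmetric, this says that $(\ell^0, \ell^1)$ is tangent to $\FF^{\circ}$ at $(x, \xi)$.
Apply (\ref{eq:frame}) to $\delta = (\ell^0, \ell^1)$.
We have $\gamma_* \partial_{z_j} = \partial_{z_j} x + \tau \partial_{z_j} \xi$, and $\gamma_* \partial_{y_k}$ is $\tau^2$ times the $k$th basis vector.
Therefore
\begin{align}
\label{eq:lift}
\ell = \lambda (\eta^0 + \tau \eta^1) + \gamma_* u, \qquad u = \sum_j \mu_j \partial_{z_j} + \sum_k \ell^2_k \partial_{y_k},
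\end{align}
where $\lambda$ does not depend on $\tau$.

We claim that $\lambda$ vanishes on $\{\sigma = 0\}$.
The vector field $v = \lambda \partial_{\sigma} + \sigma^e u$ satisfies $\gamma_* v = \sigma^e \ell$.
So, outside $Z$, it is tangent to the regular foliation defined by $\gamma^* \omega$.
Thus $L_v(\gamma^* \omega) = g \, \gamma^* \omega$ for a holomorphic function $g$ on $W \setminus Z$, and $g$ extends to $W$ by Hartogs' theorem.
It follows that the flow of $v$ preserves the zero set $Z$ of $\gamma^* \omega$.
So $\lambda = v(\sigma)$ vanishes on $Z$.
Being independent of $\tau$, it vanishes on all of $\{\sigma = 0\}$.

\emph{Step 4: conclusion.}
Let $\gamma_0$ be the restriction of $\gamma$ to $W_0 = \{\sigma = 0\}$.
It is dominant, as one sees by varying $y$, and $Z = \{\tau = 0\}$ is a hypersurface of $W_0$.
By (\ref{eq:lift}) and the claim, $\ell_i|_{W_0} = \gamma_{0*} u_i$ for vector fields $u_i$ on $W_0$ with $u_i(\tau) = 0$.
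By (\ref{eq:determinant}), Lemma \ref{lem:test} applies to $\gamma_0$ with $k = 0$.
Finally, $\gamma_0(Z)$ is the image of a non-empty open subset of $D$, so the smallest analytic set containing it is the centre of $D$.
\end{proof}

\section{The Graph of a Foliation}
\label{sec:graph}

We define graphs (\S \ref{subsec:graphs}), extend them across the singular set (\S \ref{subsec:extension}), and use them to construct local quotients (\S \ref{subsec:transport}).
For the whole section, $X$ is an open subset of $\C^n$.
We write $\Delta \subseteq X \times X$ for the diagonal, which we identify with $X$, and $p_1, p_2$ for the projections.

\subsection{Graphs and Normal Cones}
\label{subsec:graphs}

\begin{construction}
Let $R$ be an analytic subset of pure dimension $k$ in a neighbourhood of $\Delta$.
Its \emph{deformation to the normal cone} is
\[
\widetilde{R} = \text{closure of } \{ (x, \xi, t) \in TX \times \C : t \neq 0, \ (x, x + t\xi) \in R \}.
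\]
This set is analytic of pure dimension $k + 1$ near $TX \times \{0\}$, and it determines the germ of $R$ along $\Delta$.
The cone $C(R) = \widetilde{R} \cap \{t = 0\} \subseteq TX$ has pure dimension $k$ or is empty, and its image in $X$ is $R \cap \Delta$.
\end{construction}

Near a regular point, $\F$ is given by a submersion $h$.
The sets $\{h(x) = h(x')\}$ glue to a germ of manifold $\Gamma^{\circ}$ along $\Delta \setminus S$.
Its deformation $\widetilde{\Gamma}^{\circ}$ has equations $(h(x + t\xi) - h(x))/t = 0$.
So $\widetilde{\Gamma}^{\circ}$ is smooth, and $t$ is a submersion on it with zero fibre $\FF^{\circ}$.

\begin{definition}
A \emph{graph} of $\F$ is a germ $\Gamma$ of analytic set along $\Delta$, of pure dimension $n + r$, which equals $\Gamma^{\circ}$ along $\Delta \setminus S$ and satisfies $C(\Gamma) = \FF$.
\end{definition}

\begin{lemma}
\label{lem:graph_unique}
At a point of $\Delta$, every local irreducible component of a graph contains open pieces of $\Gamma^{\circ}$ arbitrarily close to that point.
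In particular, a graph is unique.
\end{lemma}

\begin{proof}
The cone of the component has dimension $n + r$, so it is not contained in $\FF_S$.
Hence the component meets $\Delta \setminus S$, where the graph equals the manifold $\Gamma^{\circ}$.
By analytic continuation, the component lies in any other graph.
\end{proof}

\begin{lemma}
\label{lem:quotient_graph}
If $\F$ is log-canonical and $f$ is a local quotient at $b$, then $\{f(x) = f(x')\}$ is a graph near $b$.
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:flat}.
The set has pure dimension $n + r$ because $f$ is flat.
Its cone contains $\FF$ and is contained in $K$, and $K = \FF$.
\end{proof}

\subsection{Extension of Graphs}
\label{subsec:extension}

\begin{proposition}
\label{prop:extension}
Suppose that the centre of every excess component contains a point near which $\F$ has a graph.
Then $\F$ has a graph.
\end{proposition}

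\begin{proof}
Put $k = n + r$.
Call $\zeta \in \FF$ \emph{extendable} if, in a neighbourhood of $(\zeta, 0)$ in $TX \times \C$, there is an analytic set $G$ of pure dimension $k + 1$ such that $G \cap \{t = 0\} = \FF$, and $G = \widetilde{\Gamma}^{\circ}$ along $\FF^{\circ} \times \{0\}$.
Every local component of $G$ meets $\{t = 0\}$ in dimension $k$, and so contains an open piece of $\widetilde{\Gamma}^{\circ}$.
Hence these germs are unique, and they glue to a germ $G$ along the open set of extendable points.
This open set contains $\FF^{\circ}$, and by assumption it meets every excess component.

\emph{Step 1: a criterion for extendability.}
Fix $\zeta \in \FF$.
Choose a linear projection $\rho : \C^{2n} \rightarrow \C^k$ and a product neighbourhood $P \times Q \subseteq \C^k \times \C^q$ of $\zeta$ in which $\rho : \FF \rightarrow P$ is a finite branched covering, of degree $d$ say.
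Let $H \subsetneq P$ be the image of $\FF_S$, which is analytic.
Let $H_0 \subseteq H$ be the image of the non-extendable points, which is closed.

Near $(P \setminus H_0) \times \{0\}$, the map $(\rho, t)$ makes $G$ a branched covering of $P \times \C$.
Its degree is $d$, because it is unramified at the points of $\FF^{\circ}$ where $\rho$ is unramified.
Its fibres define a holomorphic map $\Phi$ to the symmetric product $\mathrm{Sym}^d(\C^q)$, which we embed as a closed subvariety of an affine space.
Expand
\[
\Phi(w, t) = \sum_{j \geq 0} \Phi_j(w) \, t^j, \qquad \Phi_j \text{ holomorphic on } P \setminus H_0.
\]
We claim that $\zeta$ is extendable if every $\Phi_j$ extends holomorphically to $P$.

By Weierstrass preparation, in suitable linear coordinates there is a polydisc $P_0 \Subset P$ centred at $\rho(\zeta)$ whose distinguished boundary misses $H$.
On this compact torus, the Cauchy estimates give $|\Phi_j| \leq C \varepsilon^{-j}$ for some $C, \varepsilon > 0$.
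By the maximum principle, the same bounds hold on $P_0$.
So the series converges on $P_0 \times \{|t| < \varepsilon\}$, and its values lie in $\mathrm{Sym}^d(\C^q)$ by the identity theorem.

The corresponding branched covering $G'$ has pure dimension $k + 1$ and agrees with $G$ along $(P_0 \setminus H) \times \{0\}$.
By continuity, its zero fibre is $\FF$.
Every local component of $G'$ at a point of $\FF^{\circ} \times \{0\}$ has points over $(P_0 \setminus H) \times \{0\}$, so it coincides with the manifold $\widetilde{\Gamma}^{\circ}$.
This proves the claim.

\emph{Step 2: every point is extendable.}
Let $D$ be an excess component, and let $D^{\circ} \subseteq D$ be the set of points at which $\FF_S$ is smooth.
It is connected and dense in $D$, so it contains extendable points.
Let $\zeta \in D^{\circ}$ be a limit of extendable points of $D^{\circ}$.
For general $\rho$ and small $P \times Q$, the set $H$ is a smooth connected hypersurface and $\rho : \FF_S \rightarrow H$ is bijective.
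Then $H_0 \neq H$.
Each $\Phi_j$ is holomorphic on $P \setminus H$ and near some point of $H$, so its Laurent coefficients of negative order along $H$ vanish.
By Step 1, $\zeta$ is extendable.
Hence all points of $D^{\circ}$ are extendable.

The non-extendable points now lie in an analytic subset of $\FF$ of codimension at least two.
For any $\zeta$, the functions $\Phi_j$ therefore extend by Hartogs' theorem, and Step 1 applies again.

\emph{Step 3: descent to $X \times X$.}
The vector field $t \partial_t - \sum \xi_i \partial_{\xi_i}$ is tangent to $\widetilde{\Gamma}^{\circ}$, hence to $G$ by analytic continuation.
Take a small box $U \times \{|\xi| < \varepsilon\} \times \{|t| < \varepsilon\}$ on which $G$ is defined.
On the part where $t \neq 0$, the map $(x, \xi, t) \mapsto (x, x + t\xi)$ is a submersion onto a neighbourhood of the diagonal of $U$.
Its fibres are annuli or punctured discs, and they are integral curves of this vector field.
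So $G = \widetilde{\Gamma}$ in the box, for an analytic set $\Gamma$ of pure dimension $n + r$.
The defining properties of $G$ say that $\Gamma$ is a graph over $U$.
These graphs glue by Lemma \ref{lem:graph_unique}.
\end{proof}

\subsection{From Graphs to Quotients}
\label{subsec:transport}

From now on in this section, $\F$ is log-canonical, and the centre of every excess component contains a point at which there is a local quotient.
By Lemma \ref{lem:quotient_graph} and Proposition \ref{prop:extension}, $\F$ has a graph $\Gamma$.
Let $N \subseteq \Gamma$ be the analytic set where $\Gamma$ is singular or one of $p_1|_{\Gamma}$ and $p_2|_{\Gamma}$ is not a submersion.

\begin{lemma}
\label{lem:codimension_two}
Near $\Delta$, the set $N$ has codimension at least two in $\Gamma$.
\end{lemma}

\begin{proof}
Let $N_1$ be the union of the components of $N$ of dimension $n + r - 1$, and suppose that it meets $\Delta$.
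Since $N \cap \Delta \subseteq S$, the cone $C(N_1)$ lies in $\FF_S$.
By its dimension, it is a non-empty union of excess components.
So $N_1 \cap \Delta$ contains a point $b$ with a local quotient $f$.
Near $b$, we have $\Gamma = \{f(x) = f(x')\}$, and $N \subseteq p_1^{-1}(S) \cup p_2^{-1}(S)$.
As $f$ is flat, the right-hand side has codimension at least two in $\Gamma$.
This is a contradiction.
\end{proof}

Fix $x \in X$, and shrink $\Gamma$ around $(x, x)$.
The following two properties hold on $\Gamma^{\circ}$.
By Lemma \ref{lem:graph_unique} and analytic continuation, they hold on $\Gamma \setminus N$.
\begin{enumerate}[label=(G\arabic*)]
\item \label{g1} If $u$ is tangent to a fibre of $p_1|_{\Gamma}$, then $p_{2*} u \wedge \Pi = 0$.
\item \label{g2} The forms $p_1^* \omega$ and $p_2^* \omega$ on $\Gamma$ are proportional.
\end{enumerate}

\begin{lemma}
\label{lem:regular_point}
There is a point $z \notin S$ with $(x, z) \in \Gamma$.
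\end{lemma}

\begin{proof}
Let $X' \rightarrow X$ be the blow-up of $x$, with exceptional divisor $H$.
Let $\Gamma' \subseteq X' \times X$ be the closure of $\Gamma \setminus p_1^{-1}(x)$.
Since $\Gamma$ contains $\Delta$, the set $\Gamma'$ contains $H \times \{x\}$.
Choose a component of $\Gamma' \cap (H \times X)$ containing $H \times \{x\}$.
It has dimension $n + r - 1$ and surjects onto $H$.

Let $Z$ be a divisor lying over this component in the normalisation of $\Gamma'$, and let $W$ be a small neighbourhood of a general point of $Z$.
Then $W$ and $Z$ are smooth, $Z \rightarrow H$ is a submersion, and $Z \rightarrow H \times X$ is an immersion.
So there are coordinates $(\tau, w_1, \ldots, w_{n-1}, v_1, \ldots, v_r)$ on $W$ in which $Z = \{\tau = 0\}$ and the map to $X'$ is $(\tau^c, w)$.

Put $\Theta = \partial_{v_1} \wedge \ldots \wedge \partial_{v_r}$.
As $Z \rightarrow H \times X$ is an immersion, $p_{2*} \Theta$ vanishes nowhere.
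The map $p_2 : W \rightarrow X$ is dominant, and \ref{g1} gives $p_2^* \Pi = g \, p_{2*} \Theta$ with $g$ holomorphic.
If $p_2(Z) \subseteq S$, then $\tau$ divides $g$, and Lemma \ref{lem:test} with $k = -1$ gives a divisor of negative log-discrepancy.
This is impossible, so we can take $z \in p_2(Z) \setminus S$.
\end{proof}

\begin{proposition}
\label{prop:quotient}
The foliation $\F$ has a local quotient at $x$.
\end{proposition}

\begin{proof}
Take $z$ as in Lemma \ref{lem:regular_point}, and coordinates $(v, h) \in \C^r \times \C^q$ centred at $z$ in which the leaves are the fibres of $h$.
Let $\Gamma^{\nu}$ be the germ of the normalisation of $\Gamma$ at a point over $(x, z)$, and consider
\[
\Psi = (p_1, v \circ p_2) : \Gamma^{\nu} \rightarrow X \times \C^r.
\]
Outside $N$, the map $p_1$ is a submersion, and by \ref{g1} the map $p_2$ sends its fibres locally isomorphically onto leaves.
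So $\Psi$ is a local isomorphism outside a set of codimension at least two.

We deduce that $\Psi$ is an isomorphism of germs.
The coordinate vector fields of $X \times \C^r$ lift to $\Gamma^{\nu}$ outside that set, and the lifts extend to derivations by normality.
Composing their flows, starting from the base point, gives a holomorphic section of $\Psi$.
This section is a closed embedding into an irreducible reduced germ of the same dimension, hence an isomorphism.

By \ref{g1}, the map $h \circ p_2$ on $\Gamma^{\nu} \cong X \times \C^r$ does not depend on the second factor.
So $h \circ p_2 = f \circ p_1$ for a germ $f : (X, x) \rightarrow (\C^q, 0)$.
By \ref{g2}, $df = g \omega$ with $g$ holomorphic outside $S$, hence everywhere.
Since $p_2$ is a submersion outside $N$, the form $df$ vanishes on no hypersurface.
Thus $g$ is a unit.
\end{proof}

\section{Proof of Main Theorem}
\label{sec:main}

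Part (1) is proved in \S \ref{subsec:main_lc}, part (2) and the corollaries in \S \ref{subsec:main_terminal}, and Theorem C in \S \ref{subsec:main_canonical}.
The manifold $X$ is again arbitrary.

\subsection{Log-canonical Singularities}
\label{subsec:main_lc}

\begin{proof}[Proof of part (1) of Main Theorem]
Let $V$ be a chart, and let $\Sigma' \subseteq V$ be the union of those centres of excess components of $\F|_V$ which are contained in $\Sigma$.
This set is analytic.
The excess components over $V \setminus \Sigma'$ are the restrictions of the remaining ones, so each of their centres contains a point with a local quotient.
Proposition \ref{prop:quotient} applies to $V \setminus \Sigma'$ and gives $\Sigma \cap V = \Sigma'$.

Hence $\Sigma$ is analytic.
Each of its irreducible components shares an open subset with the centre of an excess component of $\F$, and so equals that centre.
It has dimension at least $r - 1$, and it is a log-canonical centre by Proposition \ref{prop:excess}.
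If $X$ and $\F$ are algebraic, then so is $\FF_S$, and $\Sigma$ is Zariski closed.

Let $f$ be a local quotient at $x$.
It is flat by Lemma \ref{lem:flat}, and $(X, \mathrm{div}(f_1 \cdots f_q))$ is log-canonical by (\ref{eq:comparison}).
If $f'$ is another local quotient, then $f$ and $f'$ have the same fibres near $x$, by Lemmas \ref{lem:graph_unique} and \ref{lem:quotient_graph}.
Choose a $q$-dimensional submanifold $T$ through $x$ on which $f$ is finite.
Averaging $f'$ over the fibres of $f|_T$ gives a holomorphic germ $\varphi$ with $f' = \varphi \circ f$.
By symmetry, $\varphi$ is invertible.
\end{proof}

\subsection{Log-terminal Singularities}
\label{subsec:main_terminal}

\begin{proof}[Proof of part (2) of Main Theorem]
Since $A(E) \geq a(E)$, (a) implies (b).

\emph{(b) implies (c).}
By Lemma \ref{lem:regular}, $\F$ is log-canonical.
It has no log-canonical centre in $S$, so part (1) gives a flat local quotient $f$ at every point.
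Fix a value $c \in \C^q$, and put $D_i = \{f_i = c_i\}$ and $V_j = D_1 \cap \ldots \cap D_j$.
We show by induction that the complete intersection $V_j$ is normal, and that every divisor over $V_j$ with centre in $S$ has positive log-discrepancy for the pair $(V_j, (D_{j+1} + \ldots + D_q)|_{V_j})$.

For $j = 0$, this is (\ref{eq:comparison}).
Assume it for some $j < q$.
Outside $S$, the pair has simple normal crossings and $V_{j+1}$ is smooth.
Hence $V_{j+1}$ is reduced and $(V_j, V_{j+1})$ is plt, so $V_{j+1}$ is normal.
Take a log resolution of the pair and of $S \cap V_j$ which is an isomorphism outside $S$.
Adjunction to the strict transform of $V_{j+1}$ gives the statement on log-discrepancies for $j + 1$.
For $j = q$, we find that the fibre $V_q$ is klt, so it has rational singularities.

\emph{(c) implies (a).}
Let $E \subseteq X'$ have centre in $S$.
Let $W$ be a small neighbourhood of a general point of $E$, and let $f : U \rightarrow Y \subseteq \C^q$ be a local quotient as in (c), defined near the image of that point.
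Since $S$ is the critical set of $f$, Sard's theorem shows that $f \circ \pi$ maps $E \cap W$ into a submanifold of positive codimension.
By part (2) of Lemma \ref{lem:zariski}, after shrinking $W$, the map $f \circ \pi$ lifts to some $Y' \rightarrow Y$ and sends $E$ submersively to a smooth hypersurface $P = \{y_1 = 0\}$.
Here $y_1, \ldots, y_q$ are coordinates on $Y'$.
The first integral $y_1$ vanishes on $E$, so $E$ is invariant and $a(E) = A(E)$.

Let $f_1 : U_1 = U \times_Y Y' \rightarrow Y'$ be the base change of $f$, and put $U_P = f_1^{-1}(P)$.
The fibres of $f_1$ are complete intersections with rational singularities, hence klt.
Preimages of submanifolds of $Y'$ are normal and Gorenstein.
Applying inversion of adjunction to one coordinate at a time shows that $U_P$ is klt and that $(U_1, U_P)$ is plt.
The map $W \rightarrow U_1$ exhibits $E$ as a divisor over $U_1$.
It is exceptional, because its centre lies in the singular loci of the fibres.
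So its log-discrepancy for $(U_1, U_P)$ is positive.

It remains to see that this log-discrepancy is $A(E)$.
Let $\mathrm{vol}$ be a volume form on $U$, and put $\theta = y_1^{-1} dy_1 \wedge \ldots \wedge dy_q$.
The relative dualising sheaf commutes with base change, so $(\mathrm{vol}/df) \otimes \theta$ generates $\omega_{U_1}(U_P)$.
As $E \rightarrow P$ is a submersion, $\theta$ pulls back to a nowhere vanishing logarithmic form on $W$.
By (\ref{eq:poles}), $\pi^* df$ is a unit times $t^{A_X(E) - A(E)} \theta$.
The generator therefore pulls back to a unit times $t^{A(E) - A_X(E)} \pi^* \mathrm{vol}$.
This form has order $A(E) - 1$ along $E$, as required.
\end{proof}

\begin{proof}[Proof of Corollary A]
Let $f$ be a local quotient at $x$.
The forms $df_i$ are a basis of the conormal sheaf outside $S$, hence everywhere by reflexivity.
Invariance of the divisors with centre in $S$ was shown in the proof above.
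The fibre of $f$ through $x$ is normal, so it is irreducible at $x$ and is a separatrix.
Since $f$ is constant on any separatrix, there is no other.
\end{proof}

\begin{proof}[Proof of Corollary B]
Suppose that no such divisor exists.
Then $X$ is covered by local quotients $f_{\alpha}$, and we can apply Bott's vanishing argument.
Write $df_{\alpha} = u_{\alpha\beta} \, df_{\beta}$.
Differentiating gives $du_{\alpha\beta} \wedge df_{\beta} = 0$, so the cocycle $d\log u_{\alpha\beta}$ takes values in the conormal sheaf.
Up to a non-zero constant, this cocycle represents $c_1(\mathscr{N}) \in H^1(X, \Omega^1_X)$.
The conormal sheaf has rank $q$, so $c_1(\mathscr{N})^{q+1} = 0$, a contradiction.

On $\PP^n$, a non-zero section of $\Omega^q \otimes \det \mathscr{N}$ forces $\det \mathscr{N}$ to be ample, and $q + 1 \leq n$.
\end{proof}

\subsection{Canonical Singularities}
\label{subsec:main_canonical}

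The threefold below is the familiar birational cobordism, in the sense of \cite{Wlo00}, of the standard Cremona transformation of $\PP^2$.

\begin{proof}[Proof of Theorem C]
Let $\mathbb{G}_m$ act diagonally on $(\PP^1)^3$.
Let $X_0$ be the blow-up of the points $(0, 0, 0)$ and $(\infty, \infty, \infty)$, and let $\F_0$ be the foliation by orbits.
The action is radial at these two points, so $\F_0$ is regular along both exceptional planes.
Its singular points are the other six fixed points.
At each of them, it is generated in suitable coordinates by
\[
\partial = x \partial_x + y \partial_y - z \partial_z.
\]
Put $X = X_0 \times \PP^{r-1} \times \PP^{q-2}$, and let $\F$ be generated by $\F_0$ and $\T_{\PP^{r-1}}$.
It is locally free and algebraically integrable, of rank $r$ and corank $q$.

We check that $\F$ is canonical.
By Lemma \ref{lem:regular}, we need only consider a divisor $E$ with centre in $S$.
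Locally $\Pi = \partial \wedge \partial_{u_1} \wedge \ldots \wedge \partial_{u_{r-1}}$, where the $u_i$ are coordinates on $\PP^{r-1}$.
The form $x^{-1} dx \wedge du_1 \wedge \ldots \wedge du_{r-1}$ is logarithmic along $E$, and its pairing with $\Pi$ is $1$.
So $A(E) \geq 0$ by (\ref{eq:poles}).
The first integral $xz$ vanishes on $E$, so $E$ is invariant and $a(E) = A(E) \geq 0$.

Suppose that a morphism $f : X \rightarrow Y$ to a projective variety induces $\F$ at the generic point.
Its restriction $f_0$ to a general slice $X_0 \times \{\mathrm{pt}\}$ is $\mathbb{G}_m$-invariant and has two-dimensional image.
Let $H \cong \PP^2$ be the exceptional plane over $(0, 0, 0)$.
The closure of a general orbit meets $H$, so $f_0(H) = f_0(X_0)$.
Thus $f_0|_H$ is a non-constant morphism from $\PP^2$, and it contracts no curve.

On the other hand, for $ab \neq 0$, the orbit $\{(ta, tb, 0)\}$ joins the point $(a : b : 0) \in H$ to $(\infty, \infty, 0)$.
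So $f_0$ contracts the line $\{(a : b : 0)\} \subseteq H$.
This is a contradiction.
\end{proof}

\end{document}
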